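\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ssp}{\mathsf{p}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ai}{Ai}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Sharp variance bounds for stationary KPZ]{Sharp constants in the Bal\'azs--Quastel--Sepp\"al\"ainen theorem}
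\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the KPZ equation with space-time white noise and Brownian initial data, we prove that
$c_*t^{2/3}\le \Var h(t,0)\le c_*(t+4\zeta(3))^{2/3}$ at every time $t>0$, where $2^{2/3}c_*$ is the variance of the Baik--Rains distribution. Neither $c_*$ nor $4\zeta(3)$ can be improved, and the ratio of the variance to either bound is monotone in $t$. The lower bound holds because the rescaled height decreases in the convex order. The upper bound comes from an inequality for the rightmost particle in a system of fermions.
\end{abstract}

\maketitle

\section{Main result}

Let $\xi$ be a space-time white noise, let $W$ be an independent two-sided Brownian motion with $W(0)=0$, and let $Z$ solve the stochastic heat equation
\begin{equation}\label{e.she}
\partial_tZ=\tfrac12\partial_x^2Z+\xi Z,\qquad Z(0,x)=e^{W(x)}.
\end{equation}
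Then $h=\log Z$ is the stationary solution of the KPZ equation. Its mean is $-t/24$, see \cite[Section 3]{bqs}, and we put
\[
H(t,x)=h(t,x)+\frac t{24},\qquad V(t)=\Var h(t,0).
\]
By \cite[Theorem 1.2]{bcfv},
\begin{equation}\label{e.br}
(t/2)^{-1/3}H(t,0)\Rightarrow X_0\qquad\text{as }t\to\infty,
\end{equation}
where $X_0$ has the Baik--Rains distribution \cite{br}. Two constants enter the result:
\[
c_*=2^{-2/3}\Var X_0\approx0.7247,\qquad t_*=4\zeta(3)=4\sum_{k\ge1}k^{-3}\approx4.808 .
\]

\begin{theorem}\label{t.main}
On $(0,\infty)$, the function $t^{-2/3}V(t)$ is nonincreasing and the function $(t+t_*)^{-2/3}V(t)$ is nondecreasing. Both tend to $c_*$ as $t\to\infty$. In particular,
\begin{equation}\label{e.main}
c_*\,t^{2/3}\le \Var h(t,0)\le c_*\,\big(t+4\zeta(3)\big)^{2/3}\qquad\text{for all }t>0.
\end{equation}
The constants $c_*$ and $4\zeta(3)$ are optimal, since
\begin{equation}\label{e.sharp}
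V(t)=c_*(t+t_*)^{2/3}+O(t^{-2/3})\qquad\text{as }t\to\infty.
\end{equation}
\end{theorem}

The first monotonicity extends to all convex functions and all points in space. Let $S(t,dx)$ be the two-point function of the stochastic Burgers equation. By \cite[Propositions 1.4 and 3.1]{bqs}, it is a symmetric probability measure satisfying
\begin{equation}\label{e.S}
\Var h(t,x)=\int|x-x'|\,S(t,dx').
\end{equation}
It is also the annealed law of the polymer endpoint \cite[Remark 2.2]{gk}.

\begin{theorem}\label{t.convex}
For every $y\in\R$ and every convex $\phi:\R\to\R$, the quantities
\[
\EE\,\phi\big(t^{-1/3}H(t,t^{2/3}y)\big)\qquad\text{and}\qquad\int\phi(t^{-2/3}x)\,S(t,dx),
\]
with values in $(-\infty,\infty]$, are nonincreasing in $t\in(0,\infty)$.
\end{theorem}

\subsection{Context}

Bal\'azs, Quastel and Sepp\"al\"ainen \cite{bqs} proved that $C^{-1}t^{2/3}\le V(t)\le Ct^{2/3}$ for large $t$, by estimating the motion of a second class particle. Gu and Komorowski \cite{gk} obtained these bounds for $t\ge1$ from the continuum directed polymer. The law of $h(t,0)$ was computed with the replica method by Imamura and Sasamoto \cite{is}, and rigorously by Borodin, Corwin, Ferrari and Vet\H{o} \cite{bcfv}. The limit \eqref{e.br} and the tail bounds of Corwin and Ghosal \cite{cg} together give $V(t)=(c_*+o(1))t^{2/3}$. For the limiting scaling function and its numerical values, see \cite{ps}.

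These results either leave the constants unspecified or concern the limit $t\to\infty$, and the exact formulas do not display an inequality at a given time. Theorem~\ref{t.main} provides one. For example, it gives
\[
0\le V(t)-c_*t^{2/3}\le \tfrac23c_*t_*\,t^{-1/3}\qquad\text{for all }t>0,
\]
where $\frac23c_*t_*\approx2.32$. It also shows that the best lower and upper constants in \cite[Theorem 1.1]{gk} are $c_*$ and $V(1)$. The two monotonicity statements alone imply
\[
(1+t_*)^{-2/3}\,V(1)\,t^{2/3}\le V(t)\le V(1)\,t^{2/3},\qquad t\ge1,
\]
so they determine the exponent $2/3$ without any large-time analysis. We prove the upper bound only at $x=0$, and \eqref{e.main} does not capture the Edwards--Wilkinson regime $t\to0$.

The proof of the upper bound starts from the variance identity of \cite{gk}. It shows that $-V(t)$ is the derivative at $\eps=0$ of the \emph{mean} height for the initial data $W(x)-\eps|x|$. By the formula of \cite{bcfv}, this mean is, up to explicit terms, the expected position of the rightmost particle in a system of free fermions at positive temperature. For the narrow wedge, this reading of the determinant is well known \cite{johansson,acq,dlms}, as is a second reading as a multiplicative functional at zero temperature \cite{bgorin}. We use both.

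The formula contains a ratio of Gamma functions. This ratio is an infinite product of rational factors of the type studied by Borodin and P\'ech\'e \cite{bp}. At $\eps=0$, the cubic part of the $k$-th factor shifts time by $4/k^3$, which explains $t_*$. What remains of each factor generates a unitary flow, and the main new step is to show that this flow increases the expected maximum in \emph{every} fermionic state. This is a positive commutator estimate in the spirit of Kato's smoothing identity \cite{kato}. Its nonlocal part is controlled by the Pauli principle.

Theorem~\ref{t.convex} uses no exact formula. Under the $1:2:3$ scaling, a later time corresponds to a smaller viscosity. In the exclusion process approximation of Bertini and Giacomin \cite{bg}, the viscosity is the symmetric part of the jump rates. Duhamel's formula and attractiveness show that raising it spreads out the height. Comparing monotone semigroups by interpolation is a classical method, see \cite{hp}.

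Section~\ref{s.fermion} contains the inequality for fermions. Sections~\ref{s.up} and~\ref{s.low} treat the upper and the lower bound. The estimate \eqref{e.sharp} serves only to show optimality and is proved in the appendix. An integral without limits is taken over the whole space, and $C,c$ denote positive constants that may change from line to line.

\section{Free fermions}\label{s.fermion}

For a function $f$ on $i\R$, let $f(-\partial)$ be the Fourier multiplier that sends $e^{-zu}$ to $f(z)e^{-zu}$. For $a>0$ and $x\in\R^N$, set
\[
\varphi_a(z)=\frac{z^5}{a^2-z^2},\qquad M(x)=\max_{i}x_i .
\]
The operator $\varphi_a(-\partial)$ is real and skew-symmetric. The following inequality is the core of the upper bound.

\begin{proposition}\label{p.fermion}
Let $N\ge3$ and $a>0$. For every real antisymmetric Schwartz function $\Psi$ on $\R^N$,
\begin{equation}\label{e.fermion}
\int M(x)\,\Psi(x)\sum_{i=1}^N\varphi_a(-\partial_{x_i})\Psi(x)\,dx\ge0 .
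\end{equation}
\end{proposition}

By scaling we may take $a=1$. With $Jg(u)=\int_{-\infty}^ue^{-(u-v)}g(v)\,dv$, that is, $J=(1+\partial)^{-1}$, we have
\begin{equation}\label{e.split}
\varphi_1(-\partial)=-\partial^5(1-\partial^2)^{-1}=\partial^3+\partial+\tfrac12(J-J^*).
\end{equation}
The $N$ terms in \eqref{e.fermion} are equal. In the first one we write $x=(u,\lambda)$ and restrict by symmetry to $\lambda_1>\dots>\lambda_{N-1}$. All integrals in $\lambda$ below are over this set. Since $M=\lambda_1+(u-\lambda_1)_+$ and $\int\Psi\,\varphi_1(-\partial_u)\Psi\,du=0$, the left side of \eqref{e.fermion} is a positive multiple of $\int Q(\lambda)\,d\lambda$, where
\[
Q(\lambda)=2\int_{\lambda_1}^\infty(u-\lambda_1)\,\Psi(u,\lambda)\,\varphi_1(-\partial_u)\Psi(u,\lambda)\,du .
\]
Define
\begin{gather*}
g_\lambda(x)=\Psi(\lambda_1+x,\lambda)\1_{\{x>0\}},\qquad \Phi_\lambda=\partial^2Jg_\lambda=g_\lambda'-g_\lambda+Jg_\lambda,\\
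\beta(\lambda)=\int_{-\infty}^{\lambda_1}e^{-(\lambda_1-v)}\Psi(v,\lambda)\,dv .
\end{gather*}
Antisymmetry gives $\Psi(\lambda_1,\lambda)=0$. Hence $g_\lambda\in H^1(\R)$, and $\Phi_\lambda$ is a bounded $L^2$ function supported in $[0,\infty)$. In the next two lemmas, $\|\cdot\|$ and $\la\cdot,\cdot\ra$ refer to $L^2$.

\begin{lemma}\label{l.Q}
For every $\lambda$, we have $Q(\lambda)\ge2\|\Phi_\lambda\|^2-\beta(\lambda)^2$.
\end{lemma}

\begin{proof}
We drop $\lambda$ from the notation. Since $g(0)=0$, integration by parts gives
\[
2\int_0^\infty xgg'''\,dx=3\|g'\|^2,\qquad 2\int_0^\infty xgg'\,dx=-\|g\|^2 .
\]
Moreover,
\[
\int_0^\infty xg\,(J-J^*)g\,dx=\iint_{0<y<x}(x-y)e^{-(x-y)}g(x)g(y)\,dx\,dy=\la g,J^2g\ra .
\]
The values $\Psi(v,\lambda)$ with $v<\lambda_1$ enter $Q$ only through the term $\frac12J$ in \eqref{e.split}, to which they contribute $\frac12e^{-x}\beta$ at $u=\lambda_1+x$. Therefore
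\[
Q=3\|g'\|^2-\|g\|^2+\la g,J^2g\ra+\alpha\beta,\qquad \alpha:=\int_0^\infty xe^{-x}g(x)\,dx .
\]
Put $w=J\Phi$. Plancherel's theorem and the identity
\[
3k^2-1+\frac{1-k^2}{(1+k^2)^2}=\frac{3k^4}{1+k^2}+\frac{2k^4}{(1+k^2)^2}
\]
turn the last formula into
\begin{equation}\label{e.Q}
Q=3\|\Phi\|^2+2\|w\|^2+\alpha\beta .
\end{equation}

We now bound $\alpha$. The Laplace transforms of $g$ and $w$ satisfy $\hat g(p)=(1+1/p)^2\hat w(p)$, so
\[
\alpha=-\hat g'(1)=4\int_0^\infty(1+x)e^{-x}w(x)\,dx .
\]
The function $w_0(x)=xe^{-x}$ on $[0,\infty)$ satisfies
\[
-w_0''+3w_0=2(1+x)e^{-x},\qquad \|w_0'\|^2+3\|w_0\|^2=\tfrac14+\tfrac34=1 .
\]
As $w(0)=0$, it follows that $\alpha/2=\la w',w_0'\ra+3\la w,w_0\ra$. Also $\Phi=w+w'$, so $\|\Phi\|^2=\|w\|^2+\|w'\|^2$. By the Cauchy--Schwarz inequality,
\[
\tfrac14\alpha^2\le\|w'\|^2+3\|w\|^2=\|\Phi\|^2+2\|w\|^2 .
\]
Inserting $\alpha\beta\ge-\frac14\alpha^2-\beta^2$ in \eqref{e.Q} proves the lemma.
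\end{proof}

The number $\beta(\lambda)$ involves configurations whose rightmost particle is $\lambda_1$, so it cannot be bounded in terms of $g_\lambda$ alone. It can be bounded after integration in $\lambda$.

\begin{lemma}\label{l.beta}
We have $\int\beta(\lambda)^2\,d\lambda\le2\int\|\Phi_\lambda\|^2\,d\lambda$.
\end{lemma}

\begin{proof}
We first recall the Pauli bound. If $I$ is an interval, $e\in L^2(I)$, and $Y\in L^2(I^n)$ is antisymmetric, then
\begin{equation}\label{e.pauli}
\frac1{(n-1)!}\int_{I^{n-1}}\Big(\int_Ie(v)Y(v,\mu)\,dv\Big)^2d\mu\le\frac{\|e\|^2}{n!}\int_{I^n}Y^2 .
\end{equation}
To see this, let $\|e\|=1$ and let $P_i$ be the projection onto $e$ in the $i$-th variable. Antisymmetry gives $P_iP_jY=0$ for $i\neq j$. Thus the $P_iY$ are orthogonal, and $n\|P_1Y\|^2=\sum_i\|P_iY\|^2\le\|Y\|^2$, which is \eqref{e.pauli}. The factorials in \eqref{e.pauli} amount to integrating over ordered variables on both sides.

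Let $\Psi_+(u,\lambda)=g_\lambda(u-\lambda_1)$ and $\Phi_+(u,\lambda)=\Phi_\lambda(u-\lambda_1)$, and extend both antisymmetrically to all $\lambda\in\R^{N-1}$. These functions are bounded and vanish unless $u$ is the largest coordinate. For fixed $\lambda$ they satisfy, in the sense of distributions,
\begin{equation}\label{e.rel}
\partial_u^2\Psi_+=(1+\partial_u)\Phi_+ .
\end{equation}
For $Y\in\{\Psi_+,\Phi_+\}$, $u\in\R$ and $\mu_1>\dots>\mu_{N-2}$, set
\[
bY(u,\mu)=e^{-u}\int_{-\infty}^u e^{v}\,Y(u,v,\mu)\,dv .
\]
For each $u$, apply \eqref{e.pauli} with $I=(-\infty,u)$ and $e(v)=e^{v-u}$, for which $\|e\|^2=\frac12$. Integrating in $u$ shows that $b\Psi_+$ and $b\Phi_+$ are square integrable, and
\begin{equation}\label{e.b1}
\iint(b\Phi_+)^2\,du\,d\mu\le\frac12\int\|\Phi_\lambda\|^2\,d\lambda .
\end{equation}

The integral defining $bY$ can be taken over all $v\in\R$. Integrating \eqref{e.rel} against $e^v\,dv$ therefore gives $\partial_u^2(e^ub\Psi_+)=(1+\partial_u)(e^ub\Phi_+)$, that is,
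\[
(1+\partial_u)^2\,b\Psi_+=(2+\partial_u)\,b\Phi_+ .
\]
Since $|2+ik|\le2|1+ik|^2$ for real $k$, Plancherel's theorem in $u$ yields
\begin{equation}\label{e.b2}
\iint(b\Psi_+)^2\,du\,d\mu\le4\iint(b\Phi_+)^2\,du\,d\mu .
\end{equation}
Finally, $\beta(u,\mu)=-b\Psi_+(u,\mu)$ for $u>\mu_1$, by the antisymmetry of $\Psi$ in its first two variables. The lemma follows from \eqref{e.b1} and \eqref{e.b2}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.fermion}]
Lemmas~\ref{l.Q} and~\ref{l.beta} give $\int Q(\lambda)\,d\lambda\ge0$.
\end{proof}

We next pass to infinitely many particles. A \emph{symbol} is a smooth function $f$ on $i\R$ with $|f|=1$, $f(-z)=\overline{f(z)}$, and polynomially bounded derivatives. Then $U=f(-\partial)$ is unitary and preserves real Schwartz functions. For $T>0$, we call $(f,T)$ \emph{admissible} if $U$ acts on $C_c^\infty(\R)$ by convolution with a function $A$ such that $|A(u)|\le Ce^{-cu}$ on $\R$, for some $0<c<1/(2T)$. In that case, put $\theta_T(u)=(1+e^{u/T})^{-1}$ and
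\begin{equation}\label{e.K}
\cK_s(x,y)=\int\theta_T(s-u)A(u+x)A(u+y)\,du,\qquad x,y>0,
\end{equation}
and define
\[
\tau_{f,T}(s)=\det(I-\cK_s)_{L^2(0,\infty)},\qquad m(f,T)=\int\big(\1_{\{s>0\}}-\tau_{f,T}(s)\big)\,ds .
\]
The operator $\cK_s$ is nonnegative and $\Tr\cK_s\le Ce^{-2cs}$.

Let $P_s$, $\Pi$ and $\Theta_s$ be the operators of multiplication by $\1_{(s,\infty)}$, $\1_{(-\infty,0)}$ and $\theta_T(s-\cdot)$. Shifting $x$ and $y$ by $s$ in \eqref{e.K} gives
\begin{equation}\label{e.rep1}
\tau_{f,T}(s)=\det(I-P_sU\theta_TU^*P_s).
\end{equation}
We also have $\cK_s=R^*R$ with $R(u,x)=\theta_T(s-u)^{1/2}A(u+x)$. Replacing $R^*R$ by $RR^*$ gives
\begin{equation}\label{e.rep2}
\tau_{f,T}(s)=\det(I-\Theta_s^{1/2}U\Pi U^*\Theta_s^{1/2}).
\end{equation}
In particular $0\le1-\tau_{f,T}(s)\le\min(1,Ce^{-2cs})$, so $m(f,T)\in[-\infty,\infty)$ is well defined. When $\tau_{f,T}$ is a distribution function, $m(f,T)$ is its mean.

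\begin{proposition}\label{p.mono}
Let $(f,T)$ be admissible.

(i) If $0<T'<T$, then $m(f,T')\le m(f,T)$.

(ii) Let $\nu$ be a finite positive measure on $[a_0,\infty)$, where $a_0>0$, and let $\tilde f=f\exp\int\varphi_a\,\nu(da)$. If $(\tilde f,T)$ is admissible, then $m(f,T)\le m(\tilde f,T)$.
\end{proposition}

\begin{proof}
We use two standard facts. First, suppose that operators $0\le B_n\le I$ have bounded traces and converge strongly and monotonically. Then they converge in trace norm, and $\det(I-B_n)$ converges monotonically. Second, let $K$ be the projection onto the span of real orthonormal functions $e_1,\dots,e_N$, and let $\Psi=(N!)^{-1/2}\det[e_i(x_j)]$ be their Slater determinant. Then $\Psi^2$ is a probability density, and Andr\'eief's identity gives, for any function $0\le\Theta\le1$,
\begin{equation}\label{e.slater}
\det(I-\Theta^{1/2}K\Theta^{1/2})=\int\Psi(x)^2\prod_{i=1}^N(1-\Theta(x_i))\,dx .
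\end{equation}

(i) Choose an orthonormal basis of $L^2(-\infty,0)$ consisting of real functions in $C_c^\infty(-\infty,0)$. In \eqref{e.rep2}, replace $\Pi$ by the projection onto the first $N$ of them. Let $L,L_1,L_2,\dots$ be independent logistic variables, so that $\theta_T(s-u)=\PP(u+TL>s)$. By \eqref{e.slater}, the resulting determinant is the distribution function of $\max_{i\le N}(x_i+TL_i)$. Here $x$ is independent of the $L_i$ and has a Schwartz density that does not depend on $T$. The mean of this maximum is finite and convex in $T$. By Jensen's inequality it is smallest at $T=0$, so it is nondecreasing for $T\geq0$. Letting $N\to\infty$ proves (i), by monotone convergence.

(ii) Write $\tilde U=\tilde f(-\partial)$. For an operator $0\le D\le I$ with $D\le2\theta_T$, let
\[
m_U(D)=\int\big(\1_{\{s>0\}}-\det(I-P_sUDU^*P_s)\big)\,ds .
\]
By \eqref{e.rep1}, we must prove
\begin{equation}\label{e.D}
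m_U(D)\le m_{\tilde U}(D)
\end{equation}
for $D=\theta_T$. The same definition makes sense for every finite-rank $0\le D\le I$ whose eigenfunctions with nonzero eigenvalue are Schwartz functions.

Suppose first that $D$ is the projection onto the span of real orthonormal Schwartz functions $e_1,\dots,e_N$, with $N\ge3$. Let $G=\int\varphi_a\,\nu(da)$, and let $\Psi_r$ be the Slater determinant of the functions $e^{rG(-\partial)}Ue_i$, for $r\in[0,1]$. Since $e^{rG}$ is a symbol, $\Psi_r$ is a real antisymmetric Schwartz function. By Proposition~\ref{p.fermion},
\[
\frac d{dr}\int M\Psi_r^2\,dx=2\int\nu(da)\int M\,\Psi_r\sum_i\varphi_a(-\partial_{x_i})\Psi_r\,dx\ge0 .
\]
The bound $|\varphi_a(z)|\le a_0^{-2}|z|^5$ on $i\R$ justifies the interchange. By \eqref{e.slater}, the values of $\int M\Psi_r^2$ at $r=0$ and $r=1$ are the two sides of \eqref{e.D}.

Next, let $D=\sum_jd_j\,e_j\otimes e_j$ be a finite sum, with the $e_j$ as above, $d_j\in[0,1]$, and at least three of the $d_j$ equal to $1$. The determinant is affine in each $d_j$. As in \cite{hkpv}, it is therefore an average of determinants for projections of rank at least three, with weights that do not depend on $U$. So \eqref{e.D} holds for $D$, and both sides are finite.

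Now fix $\rho>0$ and let $\theta^\rho=\max(\theta_T,\1_{(-\infty,-\rho)})\le2\theta_T$. Choose real, smooth, compactly supported orthonormal bases on $(-\infty,-\rho)$ and on $(-\rho,\infty)$, and let $\Pi_n$ project onto the first $n$ elements of each. For $n\ge3$, the operators $(\theta^\rho)^{1/2}\Pi_n(\theta^\rho)^{1/2}$ are of the form just treated, and they increase to $\theta^\rho$. Monotone convergence gives \eqref{e.D} for $D=\theta^\rho$. Since $\theta^\rho\downarrow\theta_T$ as $\rho\to\infty$, a second application gives it for $D=\theta_T$.
\end{proof}

\section{Upper bound}\label{s.up}

In this section we prove that
\begin{equation}\label{e.up}
\frac{V(t_1)}{(t_1+t_*)^{2/3}}\le\frac{V(t_2)}{(t_2+t_*)^{2/3}}\qquad\text{for }0<t_1<t_2 .
\end{equation}
For $\eps\in(0,\frac14)$, let $Z_\eps$ solve \eqref{e.she} with initial data $e^{W(x)-\eps|x|}$, and put $H_\eps(t)=\log Z_\eps(t,0)+t/24$. We begin by expressing the variance through a mean.

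\begin{lemma}\label{l.mean}
For fixed $t>0$, the variable $H_\eps(t)$ is integrable, and $\EE H_\eps(t)=-\eps V(t)+o(\eps)$ as $\eps\downarrow0$.
\end{lemma}

\begin{proof}
Let $\mathcal Z_t(x,y)$ be the Green's function of \eqref{e.she}, and let $\ssp(t,y)=\mathcal Z_t(0,y)e^{W(y)}/Z(t,0)$ be the quenched density of the polymer endpoint. The variance identity \cite[Proposition 2.1]{gk} states that $V(t)=\EE\int|y|\,\ssp(t,y)\,dy$. We have
\[
\frac{H(t,0)-H_\eps(t)}\eps=-\frac1\eps\log\int e^{-\eps|y|}\,\ssp(t,y)\,dy .
\]
By Jensen's inequality, the right side lies between $0$ and $\int|y|\,\ssp(t,y)\,dy$, and it tends to the latter as $\eps\downarrow0$. Since $\EE H(t,0)=0$, dominated convergence finishes the proof.
\end{proof}

The exact formula we need is \cite[Theorem 2.9]{bcfv}, at $X=0$ and with drifts $\beta=-b=\eps$. We state it after absorbing the factor $(2/t)^{1/3}$ into the variables and straightening the contours. Let
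\[
F(z)=e^{tz^3/6}\,\frac{\Gamma(\eps-z)}{\Gamma(\eps+z)},
\]
let $0<c<\eps$, and let $\mathrm K_{2\eps}$ be the modified Bessel function. Then, for $s\in\R$,
\begin{equation}\label{e.bcfv}
\EE\Big[2e^{\eps(H_\eps(t)-s)}\,\mathrm K_{2\eps}\big(2e^{(H_\eps(t)-s)/2}\big)\Big]=\Gamma(2\eps)\det(I-\cK)_{L^2(0,\infty)},
\end{equation}
where
\[
\cK(x,y)=\frac1{(2\pi i)^2}\int_{-c+i\R}dw\int_{c+i\R}dz\,\frac{\pi e^{-s(z-w)}}{\sin\pi(z-w)}\,\frac{F(z)}{F(w)}\,e^{wx-zy}.
\]

To put this in the setting of Section~\ref{s.fermion}, define
\begin{equation}\label{e.q}
q_a(z)=\log\frac{a+z}{a-z}-\frac{2z}a-\frac{2z^3}{3a^3}=\int_a^\infty\frac2{b^4}\,\varphi_b(z)\,db,\qquad|\Re z|<a .
\end{equation}
The two expressions agree because they have the same derivative in $a$ and both vanish as $a\to\infty$. For $\ell,\kappa>0$, let
\begin{equation}\label{e.f}
f_{\ell,\kappa}(z)=\frac{\kappa+z}{\kappa-z}\,\exp\Big(\frac{z^3}3+\sum_{k\ge1}q_{\ell k+\kappa}(z)\Big).
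\end{equation}
Write $\psi=\Gamma'/\Gamma$. Let $\gamma_{2\eps}$ and $\gamma_1$ be Gamma variables with shape parameters $2\eps$ and $1$, independent of each other and of $(\xi,W)$.

\begin{lemma}\label{l.formula}
Let $t>0$ and $\eps\in(0,\frac14)$, and set
\begin{equation}\label{e.ell}
\ell=\ell(t,\eps)=\Big(\frac t2+2\sum_{k\ge1}\frac1{(k+\eps)^3}\Big)^{1/3},\qquad\kappa=\eps\ell .
\end{equation}
Then $(f_{\ell,\kappa},T)$ is admissible for every $T>0$, and $\tau_{f_{\ell,\kappa},1/\ell}$ is the distribution function of
\begin{equation}\label{e.Y}
\ell^{-1}\big(H_\eps(t)-\log\gamma_{2\eps}-\log\gamma_1+2\psi(1+\eps)\big).
\end{equation}
Moreover, as $\eps\downarrow0$ with $t$ fixed,
\begin{equation}\label{e.mexp}
m(f_{\ell,\kappa},1/\ell)=\frac1{2\kappa}-\kappa\,\frac{2^{2/3}\,V(t)}{(t+t_*)^{2/3}}+o(\kappa).
\end{equation}
\end{lemma}

\begin{proof}
The function $F$ is a symbol. It is analytic and bounded for $0\le\Re z\le c$, and it has Gaussian decay on $\Re z=c$. A shift of contour shows that $F(-\partial)$ is convolution with
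\[
A(u)=\frac1{2\pi i}\int_{c+i\R}F(z)e^{-zu}\,dz,\qquad |A(u)|\le Ce^{-cu}.
\]
As $c\in(0,\eps)$ is arbitrary, $(F,T)$ is admissible for every $T$. We have $1/F(w)=F(-w)$ and
\[
\frac{\pi e^{-s\omega}}{\sin\pi\omega}=\int\theta_1(s-u)e^{-\omega u}\,du,\qquad0<\Re\omega<1 .
\]
Hence $\cK$ is the kernel \eqref{e.K} for the pair $(F,1)$. Using
\[
2y^\eps\mathrm K_{2\eps}(2\sqrt y)=\int_0^\infty x^{2\eps-1}e^{-x-y/x}\,dx,
\]
we can rewrite \eqref{e.bcfv} as
\[
\tau_{F,1}(s)=\EE\exp\big(-e^{H_\eps(t)-s}/\gamma_{2\eps}\big)=\PP\big(H_\eps(t)-\log\gamma_{2\eps}-\log\gamma_1\le s\big).
\]

Put $d=2\psi(1+\eps)$. The Weierstrass product for the Gamma function gives
\[
e^{dz}F(z)=\frac{\eps+z}{\eps-z}\exp\Big(\frac{tz^3}6+\sum_{k\ge1}\Big[\log\frac{k+\eps+z}{k+\eps-z}-\frac{2z}{k+\eps}\Big]\Big)=f_{\ell,\kappa}(\ell z).
\]
So the convolution kernel of $f_{\ell,\kappa}(-\partial)$ is $\ell A(\ell u-d)$, which proves admissibility. A change of variables in \eqref{e.K} gives $\tau_{f_{\ell,\kappa},1/\ell}(s)=\tau_{F,1}(\ell s-d)$, which proves the claim about \eqref{e.Y}.

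Finally, $\EE\log\gamma_1=\psi(1)$ and $\EE\log\gamma_{2\eps}=\psi(1+2\eps)-\frac1{2\eps}$. Since $2\psi(1+\eps)-\psi(1)-\psi(1+2\eps)=O(\eps^2)$, Lemma~\ref{l.mean} shows that the mean of \eqref{e.Y} is
\[
\frac1\ell\Big(\frac1{2\eps}-\eps V(t)+o(\eps)\Big)=\frac1{2\kappa}-\kappa\frac{V(t)}{\ell^2}+o(\kappa).
\]
As $\ell^3\to(t+t_*)/2$, this is \eqref{e.mexp}.
\end{proof}

\begin{proof}[Proof of \eqref{e.up}]
For small $\kappa>0$ and $i=1,2$, continuity allows us to choose $\eps_i\in(0,\frac14)$ with $\eps_i\,\ell(t_i,\eps_i)=\kappa$. Then $\eps_i\to0$ as $\kappa\to0$, so the numbers $\ell_i=\ell(t_i,\eps_i)$ satisfy $\ell_1<\ell_2$ when $\kappa$ is small. By \eqref{e.q} and \eqref{e.f},
\[
f_{\ell_1,\kappa}=f_{\ell_2,\kappa}\exp\int\varphi_a\,\nu(da),\qquad
\nu(da)=\frac2{a^4}\sum_{k\ge1}\1_{[\ell_1k+\kappa,\,\ell_2k+\kappa]}(a)\,da .
\]
The measure $\nu$ is supported in $[\ell_1,\infty)$ and has density at most $2/(\ell_1a^3)$, so it is finite. Parts (ii) and (i) of Proposition~\ref{p.mono} give
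\[
m(f_{\ell_2,\kappa},1/\ell_2)\le m(f_{\ell_1,\kappa},1/\ell_2)\le m(f_{\ell_1,\kappa},1/\ell_1).
\]
Insert \eqref{e.mexp} at both ends. The terms $1/(2\kappa)$ cancel. Dividing by $\kappa$ and letting $\kappa\downarrow0$ gives \eqref{e.up}.
\end{proof}

\section{Lower bound}\label{s.low}

We now prove Theorem~\ref{t.convex} and then complete the proof of Theorem~\ref{t.main}.

For $r,d\ge0$, let $\eta^{r,d}(s,k)$, $s\ge0$, $k\in\Z$, be the height function of the following exclusion process. At time $0$ it is a two-sided simple symmetric random walk that vanishes at the origin. Each local minimum increases by $2$ at rate $r$, and each local maximum decreases by $2$ at rate $r+d$. The law of the increments is stationary, so $\EE\,\eta^{r,d}(s,k)=-ds/2$.

\begin{lemma}\label{l.asep}
For $d\ge0$, $k\in\Z$ and $b\in\R$, the function $r\mapsto\EE\,(\eta^{r,d}(1,k)-b)_+$ is nondecreasing.
\end{lemma}

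\begin{proof}
Since $\eta^{r,d}(1,k)\in k+2\Z$, linear interpolation allows us to assume that $b\in k+2\Z$. We may also replace the process by its version with $N$-periodic increments, in which a flip at $j$ is performed at all sites of $j+N\Z$. Indeed, the height at $(1,k)$ converges in law as $N\to\infty$, by the graphical construction. It is bounded in absolute value by $|k|$ plus twice a Poisson variable of mean $2r+d$, so the expectations converge too.

Let $\mathcal X$ be the countable set of all $\eta:\Z\to\Z$ with $N$-periodic increments in $\{-1,1\}$ and $\eta(0)\in2\Z$. Write $\la\cdot,\cdot\ra$ for the pairing given by the counting measure on $\mathcal X$. Call $(\eta,\eta^+)$ an edge if $\eta^+$ is obtained from $\eta$ by one upward flip. Let $\cU$ and $\cD$ be the generators of upward and downward flips at rate one. They are bounded on $\ell^1(\mathcal X)$ and on $\ell^\infty(\mathcal X)$. Every $\eta$ has as many local minima as local maxima in a period, and this implies $\cU^*=\cD$. Thus the semigroup and its adjoint are
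\[
P^r_s=e^{s(r\cU+(r+d)\cD)},\qquad (P^r_s)^*=e^{s(r\cD+(r+d)\cU)} .
\]
For either dynamics, two ordered height functions that use the same clocks remain ordered. So both semigroups preserve increasing functions and decreasing functions.

Take the decreasing function $F=\1_{\{\eta(0)\le0\}}$ and the increasing function $G=\1_{\{\eta(k)>b\}}$. Summing over the $2^N$ choices of increments and over $\eta(0)=0,-2,-4,\dots$, we find that the periodic process satisfies
\begin{equation}\label{e.pair}
\la F,P^r_1G\ra=2^{N-1}\,\EE\,(\eta^{r,d}(1,k)-b)_+ .
\end{equation}
Let $r'>r$, $F_s=(P_s^{r'})^*F$ and $G_s=P^r_{1-s}G$. By the Poisson bound, $G_s$ tends to $1$ as $\eta(0)\to\infty$ and to $0$ as $\eta(0)\to-\infty$, faster than exponentially and uniformly in $s\in[0,1]$. Its differences along edges are therefore summable. Duhamel's formula and summation by parts give
\begin{align*}
\la F,(P_1^{r'}-P_1^r)G\ra&=(r'-r)\int_0^1\la F_s,(\cU+\cD)G_s\ra\,ds\\
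&=-(r'-r)\int_0^1\sum_{(\eta,\eta^+)}\big(F_s(\eta^+)-F_s(\eta)\big)\big(G_s(\eta^+)-G_s(\eta)\big)\,ds .
\end{align*}
This is nonnegative, because $F_s$ is decreasing and $G_s$ is increasing. Together with \eqref{e.pair}, it proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.convex}]
We use the theorem of \cite{bg} in the form given in \cite[Section 2]{bqs}, where heights have the opposite sign. For fixed $(t,x)$, as $\delta\downarrow0$,
\begin{equation}\label{e.bg}
\delta\Big(\eta^{1/2,\delta}\big(\delta^{-4}t,[\delta^{-2}x]\big)+\tfrac12\delta^{-3}t\Big)\Rightarrow H(t,x),
\end{equation}
where $[\,\cdot\,]$ is the nearest integer. The left side is centered, and its variance stays bounded as $\delta\downarrow0$, see \cite[Section 3]{bqs}.

Take $x=t^{2/3}y$ and $\delta=t^{1/3}/n$, and absorb the time $\delta^{-4}t$ into the rates. Then \eqref{e.bg} becomes
\[
\frac1n\Big(\eta^{\,r_n(t),\,n^3}\big(1,[n^2y]\big)+\frac{n^3}2\Big)\Rightarrow t^{-1/3}H(t,t^{2/3}y),\qquad r_n(t)=\frac{n^4}{2t^{1/3}} .
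\]
The left side depends on $t$ only through $r_n(t)$, which is decreasing in $t$. By Lemma~\ref{l.asep} and uniform integrability, $\EE\,(t^{-1/3}H(t,t^{2/3}y)-b)_+$ is nonincreasing in $t$ for every $b$. The means are all zero, and every convex $\phi$ is an increasing limit of piecewise linear convex functions. This proves the first assertion.

Taking $\phi(x)=x^2$ and using \eqref{e.S}, we see that
\[
\int|y-t^{-2/3}x|\,S(t,dx)=t^{-2/3}\Var h(t,t^{2/3}y)
\]
is nonincreasing in $t$ for every $y$. Since $S(t,\cdot)$ is centered, the second assertion follows by the same approximation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
The two monotonicity statements are Theorem~\ref{t.convex}, with $y=0$ and $\phi(x)=x^2$, and \eqref{e.up}. Theorem~\ref{t.convex} with $\phi(x)=(x^2-R)_+$, $R>0$, shows that the family $t^{-2/3}H(t,0)^2$, $t\ge1$, is uniformly integrable. By \eqref{e.br}, it follows that $t^{-2/3}V(t)\to c_*$. Hence also $(t+t_*)^{-2/3}V(t)\to c_*$, and \eqref{e.main} follows. The estimate \eqref{e.sharp} is proved in the appendix.
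\end{proof}

\appendix

\section{Proof of \texorpdfstring{\eqref{e.sharp}}{(1.4)}}

Let $T=(2/(t+t_*))^{1/3}$, which we assume to be small. We must show that
\begin{equation}\label{e.goal}
T^2V(t)=\Var X_0+O(T^4).
\end{equation}
Let $\gamma_1'$ be an independent copy of $\gamma_1$, and set
\[
X_T=T\big(H(t,0)-\log\gamma_1-\log\gamma_1'+2\psi(1)\big),\qquad\Xi_T(s)=\EE\,(s-X_T)_+ .
\]
Define $\Xi_0$ in the same way from $X_0$. Then $\EE X_T=\EE X_0=0$, and $\Xi_T\to\Xi_0$ pointwise as $T\to0$, by \eqref{e.br} and uniform integrability. Since $\Var\log\gamma_1=\pi^2/6$,
\begin{equation}\label{e.varX}
T^2V(t)+\frac{\pi^2T^2}3-\Var X_0=2\int\big(\Xi_T(s)-\Xi_0(s)\big)\,ds .
\end{equation}

(i) \emph{Kernel estimates.} Let $z=x+iy$ with $0\le x\le2$, and let $a\ge4$. The two expressions in \eqref{e.q} give, respectively,
\[
\Re q_a(z)\le\frac{C+2xy^2}{a^3},\qquad|q_a(z)|\le\frac{C|z|^5}{a^5}.
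\]
For $\kappa\in[0,1]$, put $G=\sum_{k\ge1}q_{k/T+\kappa}$. Then $|G(z)|\le CT^5|z|^5$, and $|e^{z^3/3+rG(z)}|\le Ce^{-xy^2/2}$ for $r\in[0,1]$ and small $T$. Let $A_{T,\kappa}$ be the convolution kernel associated with the symbol $g_{T,\kappa}=e^{z^3/3+G}$. Write $A_T=A_{T,0}$ and $A_0=\Ai$. Integrating over $\Re z=2$, we obtain for all $u\in\R$ and $0\le j\le3$
\begin{equation}\label{e.A}
|A_{T,\kappa}(u)|+|\Ai^{(j)}(u)|\le Ce^{-2u},\qquad|A_T(u)-\Ai(u)|\le CT^5e^{-2u}.
\end{equation}

(ii) \emph{A formula for $\Xi_T$.} This is a version of the stationary formula of \cite{bcfv}, and we derive it in the form that we need. In the space $\R\oplus L^2(0,\infty)$, let $e=(1,0)$, and for $T\ge0$ let
\begin{gather*}
v_T(u)=\Big(1-\int_u^\infty A_T,\ A_T(u+\cdot)\Big),\\
\cG_T(s)=(s\oplus I)-\int_s^\infty\big(v_T(u)\otimes v_T(u)-e\otimes e\big)\,du .
\end{gather*}
We claim that, with $L$ logistic,
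\begin{equation}\label{e.gram}
\cG_T(s)\ge0,\qquad\Xi_T(s)=\det\EE\,\cG_T(s-TL).
\end{equation}

Take $\ell,\kappa$ as in \eqref{e.ell}, and abbreviate $g=g_{1/\ell,\kappa}$ and $A=A_{1/\ell,\kappa}$. Then $f_{\ell,\kappa}=\frac{\kappa+z}{\kappa-z}\,g$. The symbol $\frac{\kappa+z}{\kappa-z}$ acts by
\[
\phi\mapsto-\phi+2\kappa\int_{-\infty}^{\,\cdot}e^{-\kappa(\cdot-v)}\phi(v)\,dv ,
\]
and its inverse is the reflected operator. These formulas show that it maps $L^2(-\infty,0)$ onto $L^2(-\infty,0)\oplus\R\,e^{-\kappa u}\1_{\{u>0\}}$. Moving the contour across the pole $z=\kappa$, we find that $g(-\partial)$ maps $e^{-\kappa u}\1_{\{u>0\}}$ to
\[
\chi(u)=g(\kappa)e^{-\kappa u}-\int_0^\infty A(u+x)e^{\kappa x}\,dx .
\]
Hence $(\alpha,\phi)\mapsto\alpha\sqrt{2\kappa}\,\chi+\int_0^\infty A(\cdot+x)\phi(x)\,dx$ is an isometry from $\R\oplus L^2(0,\infty)$ onto the range of the projection $U\Pi U^*$ in \eqref{e.rep2}. The determinant in \eqref{e.rep2} is that of the compression of $1-\Theta_s=\EE\,\1_{(-\infty,\,s-L/\ell)}$ to this range. With $v(u)=(\chi(u),A(u+\cdot))$, this gives
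\begin{gather*}
\frac{\tau_{f_{\ell,\kappa},1/\ell}(s)}{2\kappa}=\det\EE\,\cG(s-L/\ell),\\
\cG(s):=\Big(\frac1{2\kappa}\oplus I\Big)-\int_s^\infty v(u)\otimes v(u)\,du\ge0 .
\end{gather*}

Now let $\eps\downarrow0$ with $t$ fixed, so that $1/\ell\to T$. Since $g(\kappa)=1+O(\kappa^3)$,
\[
\frac1{2\kappa}-\int_s^\infty g(\kappa)^2e^{-2\kappa u}\,du\to s .
\]
By \eqref{e.A} and dominated convergence, $\cG(s)-\cG_T(s)$ and $\EE\,\cG(s-L/\ell)-\EE\,\cG_T(s-TL)$ tend to zero in trace norm. On the other hand,
\[
\frac{\PP(-\log\gamma_{2\eps}\le y)}{2\eps}=\frac1{\Gamma(1+2\eps)}\int_{-\infty}^ye^{-2\eps x-e^{-x}}\,dx\to\EE\,(y+\log\gamma_1')_+
\]
locally uniformly in $y$, and the left side is at most $C(1+y_+)$. The integrable variables $H_\eps(t)$ increase to $H(t,0)$. So Lemma~\ref{l.formula} and dominated convergence give $\tau_{f_{\ell,\kappa},1/\ell}(s)/(2\kappa)\to\Xi_T(s)$. This proves \eqref{e.gram} for $T>0$. Letting $T\to0$ proves it for $T=0$.

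(iii) \emph{Expansion.} Let $\omega(s)=e^{-2s}+e^{-4s}$, and let $\|\cdot\|_1$ be the trace norm. By \eqref{e.A}, we have $\|\cG_T(s)-\cG_0(s)\|_1\le CT^5\omega(s)$ and $\|\cG_0^{(j)}(s)\|_1\le C\omega(s)$ for $2\le j\le4$. The variable $L$ is symmetric, with variance $\pi^2/3$ and exponential tails. Taylor's formula therefore gives, in trace norm,
\[
\Delta(s):=\EE\,\cG_T(s-TL)-\cG_0(s)=\frac{\pi^2T^2}6\,\cG_0''(s)+O(T^4\omega(s)).
\]
In particular $\|\Delta(s)\|_1\le C$ for $s\ge-R$, where $R=\frac12\log(1/T)$.

If $\cG\ge0$ and $\cG-I$ is trace class, then the $j$-th derivative of the determinant at $\cG$ in a direction $\Delta$ is bounded by $e^{j+\Tr(\cG-I)}\|\Delta\|_1^j$. To see this, expand in an eigenbasis of $\cG$ and use $x\le e^{x-1}$ for each eigenvalue that is not differentiated.

Put $E(s)=e^{\Tr(\cG_0(s)-I)}$. The function $\int_u^\infty\Ai$ is bounded, and $\int_s^\infty(u-s)\Ai(u)^2\,du\ge c|s|^{3/2}$ for $s\le0$. Hence
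\[
E(s)\le Ce^s\quad(s\ge0),\qquad E(s)\le Ce^{-c|s|^{3/2}}\quad(s\le0).
\]
The operator $\cG_0'(s)=v_0(s)\otimes v_0(s)$ has rank one, so the determinant is affine in that direction. It follows that $\Xi_0''(s)$ equals the first derivative of the determinant at $\cG_0(s)$ in the direction $\cG_0''(s)$. Expanding along the segment $\cG_0(s)+r\Delta(s)\ge0$, $r\in[0,1]$, we obtain for $s\ge-R$
\begin{equation}\label{e.Xi}
\Big|\Xi_T(s)-\Xi_0(s)-\frac{\pi^2T^2}6\,\Xi_0''(s)\Big|\le CT^4\big(\omega(s)+\omega(s)^2\big)E(s).
\end{equation}
The function $(\omega+\omega^2)E$ is integrable on $\R$.

The same determinant bounds show that $\Xi_T(-R)$, $\Xi_0(-R)$ and $\Xi_0'(-R)$ are at most $Ce^{-cR^{3/2}}$, which is smaller than any power of $T$. In particular,
\[
\int_{-R}^\infty\Xi_0''(s)\,ds=1-\Xi_0'(-R)=1+O(T^4).
\]
The moments $\EE Z(1,0)$ and $\EE Z(1,0)^{-2}$ are finite, see the proof of \cite[Lemma 2.6]{gk}. So $\EE|H(1,0)|^3<\infty$, and Theorem~\ref{t.convex} gives $\EE|X_T|^3\le C$ for small $T>0$. By Fatou's lemma this also holds for $T=0$. The Cauchy--Schwarz inequality now yields
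\[
\int_{-\infty}^{-R}\Xi_T(s)\,ds=\frac12\EE\,(-R-X_T)_+^2\le\frac12\,\Xi_T(-R)^{1/2}\big(\EE|X_T|^3\big)^{1/2}=O(T^4),
\]
and the same bound holds with $\Xi_0$ in place of $\Xi_T$. Integrating \eqref{e.Xi}, we conclude that the right side of \eqref{e.varX} equals $\pi^2T^2/3+O(T^4)$. This proves \eqref{e.goal}, and hence \eqref{e.sharp}. \qed

\begin{thebibliography}{99}

\bibitem{acq} G.~Amir, I.~Corwin, and J.~Quastel, ``Probability distribution of the free energy of the continuum directed random polymer in $1+1$ dimensions'', Comm. Pure Appl. Math. 64 (2011), 466--537.

\bibitem{br} J.~Baik and E.~Rains, ``Limiting distributions for a polynuclear growth model with external sources'', J. Stat. Phys. 100 (2000), 523--541.

\bibitem{bqs} M.~Bal\'azs, J.~Quastel, and T.~Sepp\"al\"ainen, ``Fluctuation exponent of the KPZ/stochastic Burgers equation'', J. Amer. Math. Soc. 24 (2011), 683--708.

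\bibitem{bg} L.~Bertini and G.~Giacomin, ``Stochastic Burgers and KPZ equations from particle systems'', Comm. Math. Phys. 183 (1997), 571--607.

\bibitem{bcfv} A.~Borodin, I.~Corwin, P.~Ferrari, and B.~Vet\H{o}, ``Height fluctuations for the stationary KPZ equation'', Math. Phys. Anal. Geom. 18 (2015), Art. 20.

\bibitem{bgorin} A.~Borodin and V.~Gorin, ``Moments match between the KPZ equation and the Airy point process'', SIGMA 12 (2016), 102.

\bibitem{bp} A.~Borodin and S.~P\'ech\'e, ``Airy kernel with two sets of parameters in directed percolation and random matrix theory'', J. Stat. Phys. 132 (2008), 275--290.

\bibitem{cg} I.~Corwin and P.~Ghosal, ``KPZ equation tails for general initial data'', Electron. J. Probab. 25 (2020), Paper No. 66.

\bibitem{dlms} D.~Dean, P.~Le Doussal, S.~Majumdar, and G.~Schehr, ``Finite-temperature free fermions and the Kardar--Parisi--Zhang equation at finite time'', Phys. Rev. Lett. 114 (2015), 110402.

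\bibitem{gk} Y.~Gu and T.~Komorowski, ``Another look at the Bal\'azs--Quastel--Sepp\"al\"ainen theorem'', arXiv preprint (2022).

\bibitem{hp} I.~Herbst and L.~Pitt, ``Diffusion equation techniques in stochastic monotonicity and positive correlations'', Probab. Theory Related Fields 87 (1991), 275--312.

\bibitem{hkpv} J.~B.~Hough, M.~Krishnapur, Y.~Peres, and B.~Vir\'ag, ``Determinantal processes and independence'', Probab. Surv. 3 (2006), 206--229.

\bibitem{is} T.~Imamura and T.~Sasamoto, ``Stationary correlations for the 1D KPZ equation'', J. Stat. Phys. 150 (2013), 908--939.

\bibitem{johansson} K.~Johansson, ``From Gumbel to Tracy--Widom'', Probab. Theory Related Fields 138 (2007), 75--112.

\bibitem{kato} T.~Kato, ``On the Cauchy problem for the (generalized) Korteweg--de Vries equation'', Adv. Math. Suppl. Stud. 8 (1983), 93--128.

\bibitem{ps} M.~Pr\"ahofer and H.~Spohn, ``Exact scaling functions for one-dimensional stationary KPZ growth'', J. Stat. Phys. 115 (2004), 255--279.

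\end{thebibliography}

\end{document}
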